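\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\loss}{loss}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Convex cocompact subgroups of surface-by-free groups}
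\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a closed surface of genus at least $2$, let $Q<\Mod(S)$, and let $\Ga_Q<\Mod(S,x)$ be the corresponding extension of $Q$ by $\pi_1(S)$. Suppose that $Q$ has $k$ generators and that its nontrivial elements move every vertex of the curve complex a distance at least $L(S,k)$. We prove that every finitely generated, purely pseudo-Anosov subgroup of $\Ga_Q$ is convex cocompact. This answers the question of Farb--Mosher inside Mosher's hyperbolic surface-by-free groups and inside random surface-by-free groups, in every genus. Earlier results of this kind required $Q$ to be abelian. The proof has three parts: (1) a flaring inequality for the trees dual to a tight geodesic, (2) a linear bound on the complexity of $2$-complexes immersed in a tree of such trees, and (3) an argument that converts this bound into quasiconvexity.
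\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus at least $2$ with a marked point $x$. The preimage $\Ga_Q<\Mod(S,x)$ of a subgroup $Q<\Mod(S)$ fits into the Birman exact sequence
\[1\to\pi_1(S)\to\Ga_Q\to Q\to1.\]
A finitely generated subgroup of a mapping class group is \emph{convex cocompact} if its orbit map to the curve complex is a quasi-isometric embedding, and $Q$ is convex cocompact exactly when $\Ga_Q$ is hyperbolic \cite{FM,Ham,KL}. Convex cocompact groups are \emph{purely pseudo-Anosov}: each element of infinite order is pseudo-Anosov. Whether the converse holds for finitely generated groups is a question of Farb and Mosher \cite[Question 1.5]{FM}.

We study this question for subgroups of $\Ga_Q$. Define the \emph{displacement} of $Q$ on the curve complex $\ca C(S)$ by
\[\disp(Q)=\inf\{d(c,fc): c\text{ a vertex of }\ca C(S),\ 1\ne f\in Q\}.\]

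\begin{mainthm}[Purely pseudo-Anosov subgroups]\label{thm:A}
For each $S$ and $k$ there is a constant $L=L(S,k)$ with the following property. If $Q<\Mod(S)$ is generated by $k$ elements and $\disp(Q)\ge L$, then every finitely generated, purely pseudo-Anosov subgroup $G<\Ga_Q$ is convex cocompact in $\Mod(S,x)$.
\end{mainthm}

Nothing is assumed about the rank or the displacement of $G$, and $G$ is not assumed to be finitely presented. The hypotheses force $Q$ to be free and convex cocompact (Lemma \ref{lem:tree}), so $\Ga_Q$ is a hyperbolic surface-by-free group.

The conclusion of Theorem \ref{thm:A} was obtained for $Q=1$ by Kent--Leininger--Schleimer \cite{KLS}, for cyclic $Q$ by Dowdall--Kent--Leininger \cite{DKL} and Leininger--Russell \cite{LR}, and for abelian $Q$ by Ryang \cite{Ryang}, who asks for which $Q$ it holds. As far as we know, it had not been established for any $Q$ containing a nonabelian free group. Outside the Birman sequence, the Farb--Mosher question has a positive answer in admissible right-angled Artin subgroups \cite{KMT}, in the genus-$2$ Goeritz group by the paper of Tshishiku \cite{Tsh} that prompted this work, and in the genus-$2$ handlebody group \cite{CL}. It also has a positive answer for undistorted subgroups of mapping class groups \cite{BBKL}.

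\paragraph{Distorted subgroups.}
Dowdall--Kent--Leininger show, for every convex cocompact $Q$, that a \emph{quasiconvex} purely pseudo-Anosov subgroup of $\Ga_Q$ is convex cocompact \cite[Thm.\ 1.2]{DKL}. When $Q$ is infinite cyclic, $\Ga_Q$ is a Kleinian group, and they get quasiconvexity from the tameness and covering theorems. For larger $Q$ it has to be assumed. The next theorem supplies it.

\begin{mainthm}[Quasiconvex or non-filling]\label{thm:B}
Let $Q$ be as in Theorem \ref{thm:A}, and let $G<\Ga_Q$ be finitely generated. If every nontrivial element of $G\cap\pi_1(S)$ fills $S$, then $G$ is quasiconvex in $\Ga_Q$.
\end{mainthm}

\begin{rmk}[Incoherence]
No analogue of tameness can hold for all finitely generated subgroups of $\Ga_Q$. For instance, if $Q$ is a nonabelian free subgroup of the Torelli group, then $\Ga_Q$ has finitely generated subgroups that are not finitely presented \cite[Thm.\ 4.6]{KrW}. So the filling hypothesis is needed even to show that $G$ is finitely presented.
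\end{rmk}

\paragraph{Examples.}
Theorems \ref{thm:A} and \ref{thm:B} apply to the standard constructions of hyperbolic surface-by-free groups, those of Mosher \cite{Mosher} and Taylor--Tiozzo \cite{TT}.

\begin{cor}[High powers and random subgroups]\label{cor:examples}
Every finitely generated, purely pseudo-Anosov subgroup of $\Ga_Q$ is convex cocompact in each of the following cases.
\begin{enumerate}
\item[(i)] $Q=\langle f_1^n,\dots,f_k^n\rangle$, where $f_1,\dots,f_k$ are independent pseudo-Anosov classes and $n$ is sufficiently large.
\item[(ii)] With probability tending to $1$ as $n\to\infty$, $Q$ is generated by $k$ independent random walks of length $n$. Here the step distribution is symmetric, and its support is finite and generates a nonelementary subgroup of $\Mod(S)$.
\end{enumerate}
\end{cor}

\begin{proof}
Fix a curve $c$, and consider the $2k$ generators and inverses. Let $m$ be the minimum of $d(c,fc)$ over these, and let $E$ be the maximum of the Gromov products $(fc|f'c)_c$ over distinct pairs. Then $m-2E\to\infty$. In (i) this holds because $E$ is bounded. In (ii) it holds in probability, because $m$ grows linearly and $E$ sublinearly \cite{TT}. By (C1) of \S\ref{sec:curves}, applied to the powers of a cyclically reduced word, $\disp(Q)\ge m-2E-2\de$.
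\end{proof}

\begin{rmk}[Scope]
We do not settle the Farb--Mosher question in general, nor inside $\Ga_Q$ for every convex cocompact $Q$. The constant $L$ is not explicit, since Lemma \ref{lem:polygon} is proved by compactness.
\end{rmk}

\paragraph{Techniques.}
Two results drive the proof. For a geodesic segment $\ga$ and a multicurve $\mu$, let $|\ga|_\mu$ count the crossings of $\ga$ with $\mu$.

\begin{mainthm}[Flaring]\label{thm:C}
There is $B=B(S)$ such that, if $i,j\ge1$ and $\si_{-i},\dots,\si_j$ is part of a tight geodesic in $\ca C(S)$, then every generic geodesic segment $\ga$ satisfies
\[|\ga|_{\si_0}\le B\left(\frac{|\ga|_{\si_{-i}}}{i}+\frac{|\ga|_{\si_j}}{j}+1\right).\]
\end{mainthm}

This resembles the flaring condition of Bestvina--Feighn \cite{BF}. The constant does not depend on any bound on subsurface projections, and this is why $L$ depends only on $S$ and $k$.

We map a $Q$-tree $T$ to $\ca C(S)$ using tight geodesics. Over each point of $T$ we place the tree dual to the corresponding multicurve, following the description of the curve complex of $(S,x)$ in \cite{KLS}. The result is a contractible $2$-complex $\ca X$, on which any $G$ as in Theorem \ref{thm:B} acts freely.

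\begin{mainthm}[Linear bound]\label{thm:D}
Let $Q$ and $G$ be as in Theorem \ref{thm:B}. There is a constant $C$ such that the triangles of any finite complex $Y$ immersed in $\ca X/G$ can be partitioned into at most
\[C\big(b_1(Y)+\cost(Y)\big)\]
bands.
\end{mainthm}

A \emph{band} is a strip of triangles of bounded diameter, and $\cost(Y)$ is at most the number of free edges of $Y$. Both are defined in \S\ref{sec:bands}. Theorem \ref{thm:D} is modeled on the uniform negative immersions of Louder--Wilton \cite{LW}. The use of Euler characteristic bounds to prove local quasiconvexity goes back at least to Mart\'inez-Pedroza--Wise \cite{MPW}. Their curvature hypotheses are not available here, and we argue differently.

\paragraph{About the proof of Theorem \ref{thm:D}.}
The fibers of $Y\to T/Q$ are ribbon graphs. As the fiber moves, its boundary cycles persist except for a number of surgeries, and Euler characteristic controls that number. Theorem \ref{thm:C} says that a boundary path which persists must grow in one of two directions. Since $Y$ is finite, the total length of the fibers is bounded by the number of surgeries. The branch points of $T$ contribute an error term. It is bounded by the size of a single fiber on each long edge of $T/Q$, and is absorbed by choosing the smallest fiber.

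\paragraph{About the proof of Theorem \ref{thm:B}.}
We fold a van Kampen diagram to an immersion in $\ca X/G$, then repeatedly discard the part near its boundary and apply Theorem \ref{thm:D}. Each round halves the number of bands, up to a constant. This bounds the depth of the diagram logarithmically, which is enough to show that $G\to\ca X$ is a quasi-isometric embedding.

\section{Background and auxiliary results}

\subsection{Lines, regions and trees}

Fix a hyperbolic metric on $S=\HH^2/\pi_1(S)$. A \emph{curve} is a simple closed geodesic, and a \emph{multicurve} is a nonempty union of disjoint curves. For a multicurve $\mu$, a \emph{$\mu$-line} is a component of its preimage in $\HH^2$, and a \emph{$\mu$-region} is a component of the complement of these lines. The dual tree $\ca T_\mu$ has the regions as vertices and the lines as edges. It is planar, so the edges at each vertex are cyclically ordered.

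The group $\Mod(S,x)$ acts on $\partial\HH^2$ preserving orientation, extending the action of $\pi_1(S)$. An element with image $f\in\Mod(S)$ therefore induces an isomorphism of planar trees $\ca T_\mu\to\ca T_{f\mu}$. An element of $\pi_1(S)$ that preserves a $\mu$-line or a $\mu$-region does not fill $S$. A non-filling element of $\pi_1(S)$ is not pseudo-Anosov in $\Mod(S,x)$ \cite{Kra}.

A \emph{segment} always means an open geodesic segment in $\HH^2$ that is \emph{generic}: it is transverse to all lifts of curves and avoids the countably many points where two lifts cross. We write $|\ga|_\mu$ for the number of $\mu$-lines meeting $\ga$.

\subsection{The curve complex}\label{sec:curves}

Write $d$ for the distance in the $1$-skeleton of $\ca C(S)$, $(a|b)_c$ for the Gromov product, and $i(a,b)$ for the intersection number. Recall that $d(a,b)\le i(a,b)+1$. Subsurfaces are connected and essential. They may be annuli or all of $S$, but not pairs of pants. A multicurve \emph{cuts} $Z$ if it cannot be isotoped off $Z$, and $d_Z$ is the subsurface projection distance. We use the following facts.

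\begin{enumerate}
\item[(C1)] \emph{Hyperbolicity} \cite{MM1}. There is an integer $\de$ such that $(a|b)_o\ge\min\{(a|c)_o,(c|b)_o\}-\de$, and such that every geodesic from $a$ to $b$ has a vertex within $(a|b)_o+\de$ of $o$. As a standard consequence, if $d(c_i,c_{i+1})\ge m>2E+2\de$ and $(c_{i-1}|c_{i+1})_{c_i}\le E$ for all $i$, then $d(c_0,c_n)\ge n(m-2E-2\de)$.

\item[(C2)] \emph{Bounded geodesic image} \cite[Thm.\ 3.1]{MM2}. If every vertex of a geodesic cuts a proper subsurface $Z$, then its $d_Z$-diameter is bounded by a constant depending only on $S$.

\item[(C3)] \emph{Tight geodesics} \cite[\S4]{MM2}. Two curves at distance $n$ are the ends of a sequence of multicurves $\si_0,\dots,\si_n$ with the following properties. For $i\ne j$, each component of $\si_i$ is at distance $|i-j|$ from each component of $\si_j$. For $0<i<n$, $\si_i$ is the boundary of the subsurface filled by $\si_{i-1}\cup\si_{i+1}$.

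\item[(C4)] \emph{Minimal curves} \cite{MM1,Bow}. Let $a,b$ be curves that fill. Call a curve \emph{minimal for $(a,b)$} if it minimizes $s\,i(\cdot,a)+t\,i(\cdot,b)$ for some $s,t>0$. There is $D_0=D_0(S)$ such that each vertex of a geodesic from $a$ to $b$ is within $D_0$ of a minimal curve. (Up to a factor $\sqrt2$, this sum is length in the flat metric built from $s\times t$ rectangles dual to $a\cup b$. So the statement is that short curves along a Teichm\"uller geodesic track a geodesic of $\ca C(S)$.)

\item[(C5)] \emph{Limits} \cite{Kla}. Let $\nu$ be a minimal geodesic lamination, and let $Z$ be the subsurface it fills. Suppose that multicurves $\al_n$ cut $Z$ and converge in the Hausdorff topology to a lamination that does not cross $\nu$ transversely. Then $d_Z(\si,\al_n)\to\infty$ for each curve $\si$ cutting $Z$. (If $Z$ is an annulus, this holds because the crossing angles tend to $0$. Otherwise every projective limit of the projections is supported on $\nu$, so they converge to the boundary of $\ca C(Z)$.)
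\end{enumerate}

\subsection{Groups of large displacement}

The next lemma is a version of a familiar argument with minimal carrier graphs; compare \cite{KaW,Souto}.

\begin{lem}\label{lem:tree}
Given $k$ and a function $\psi\colon\mathbb N\to\mathbb N$ with $\psi(E)>2E+2\de$, there is $L$ with the following property. Let $Q\ne1$ be $k$-generated with $\disp(Q)\ge L$. Then there are an integer $E$, a free cocompact action of $Q$ on a tree with all valences between $2$ and $2k$, and an equivariant map $v\mapsto c_v$ from its vertices to curves, such that
\[d(c_v,c_w)\ge\psi(E)\qquad\text{and}\qquad(c_u|c_w)_{c_v}\le E\]
whenever $u,w$ are distinct neighbors of $v$. In particular $Q$ is free and convex cocompact.
\end{lem}

\begin{proof}
Consider finite connected graphs of rank at most $k$, together with a surjection of the fundamental group onto $Q$ and an equivariant simplicial map of the universal cover to $\ca C(S)$. Choose one with the fewest edges. It has no vertex of valence $1$. So it is a union of at most $3k$ maximal arcs with bivalent interior, where we choose a base vertex if it is a circle. Each arc lifts to a path that maps to a geodesic.

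Set $E(D)=6D+4\de+2$. Go through the arcs in order of increasing length, starting with $D=0$. As long as the next arc has length at most $\psi(E(D))+2D$, call it \emph{small} and add its length to $D$. The final value of $D$ is bounded in terms of $k$, $\psi$ and $\de$. Take $L$ larger than this bound, and put $E=E(D)$. A cycle of small arcs would be trivial in $Q$, and one of its edges could be deleted. Thus the small arcs form a forest.

In the universal cover, choose equivariantly a center in each component of this forest, counting isolated vertices as components. Consider two arcs that leave the same component. Let $y_1,y_2\in\ca C(S)$ be the images of the points at distance $E$ along them. Then $d(y_1,y_2)\ge E$. Otherwise we could replace the initial part of the first arc by a shorter path between these two points, and still have a surjection onto $Q$. (The arcs are longer than $2E$, so this works even for the two ends of one arc.)

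Let $o$ be the image of the center of the component, and let $o_1,o_2$ be the images of the centers at the far ends of the two arcs. Then $(y_1|y_2)_o\le E/2+D$ and $(y_i|o_i)_o\ge E-2D>E/2+D+2\de$. By (C1), $(o_1|o_2)_o\le E/2+D+2\de\le E$. Also $d(o,o_i)\ge\psi(E)$.

Now collapse each component of the forest to its center. By (C1) the resulting tree is quasi-isometrically embedded in $\ca C(S)$, so the surjection onto $Q$ is an isomorphism.
\end{proof}

\section{Flaring along tight geodesics}\label{sec:flaring}

We prove Theorem \ref{thm:C} in two steps. Minimal curves satisfy the inequality for an elementary reason. Tightness then bounds the crossings with $\si_0$ by the crossings with two nearby minimal curves.

\subsection{Two crossing estimates}

\begin{lem}\label{lem:minimal}
If $c$ is minimal for $(a,b)$ and crosses both $a$ and $b$, then every segment $\ga$ satisfies
\[|\ga|_c\le\frac{2|\ga|_a}{i(c,a)}+\frac{2|\ga|_b}{i(c,b)}+1.\]
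\end{lem}

\begin{proof}
Let the weight $w$ of a path be $s$ times its number of crossings with $a$ plus $t$ times its number of crossings with $b$. The image of an essential loop contains an embedded essential loop, so every essential loop has weight at least $w(c)$.

Project to $S$ the part of $\ga$ between two consecutive $c$-lines, and close it up with an arc of $c$ of weight at most $w(c)/2$. The resulting loop is essential, since the two lines are distinct. So this part of $\ga$ has weight at least $w(c)/2$. Hence $|\ga|_c-1\le2w(\ga)/w(c)$, which implies the lemma.
\end{proof}

\begin{lem}\label{lem:polygon}
For each $R$ there is $B_0=B_0(S,R)$ with the following property. Let $\si$ be a curve, and let $\al,\be$ be multicurves that together fill $S$. Suppose that for each subsurface $Z$ cut by $\si$, some $\mu\in\{\al,\be\}$ cuts $Z$ and has $d_Z(\si,\mu)\le R$. Then $|\ga|_\si\le B_0$ for every segment $\ga$ with $|\ga|_\al=|\ga|_\be=0$.
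\end{lem}

\begin{proof}
Suppose there are examples $\si_n,\al_n,\be_n,\ga_n$ with $|\ga_n|_{\si_n}\to\infty$. The segment $\ga_n$ lies in a complementary polygon of $\al_n\cup\be_n$, so it projects to an embedded arc in $S$. Consider its \emph{itinerary}, the sequence of $\si_n$-lines that it crosses. We use only two properties, both invariant under homeomorphisms of $S$:
\begin{itemize}
\item the sequence is the itinerary of a lift of an embedded arc;
\item no $\al_n$-line or $\be_n$-line separates two of its terms.
\end{itemize}

Up to homeomorphism there are finitely many pairs consisting of a curve and a system of disjoint, non-parallel essential arcs in its complement. So we may assume that $\si_n=\si$, and that the arcs of $\ga_n$ between successive crossings are parallel to arcs of a fixed system. The strands crossing an annular neighborhood of $\si$ are disjoint. After applying a power of the Dehn twist about $\si$, they all twist a bounded amount. Triples of consecutive terms of the itineraries now lie in finitely many $\pi_1(S)$-orbits.

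Translating and passing to a subsequence, we get a bi-infinite sequence of $\si$-lines, each finite part of which occurs in the $n$th itinerary for all large $n$. Consecutive lines are a definite distance apart, and the path that follows their common perpendiculars has steps of bounded length. This path is a quasigeodesic, and the geodesic $g$ with the same ends crosses the lines in order, at bounded intervals. The image of $g$ in $S$ is simple, since a transverse self-crossing would force one in the $n$th arc for large $n$. So its closure contains a minimal lamination $\nu$, and $\nu$ crosses $\si$. Let $Z$ be the subsurface filled by $\nu$.

After passing to a subsequence and possibly exchanging names, $\al_n$ cuts $Z$, $d_Z(\si,\al_n)\le R$, and $\al_n$ has a Hausdorff limit. By (C5) this limit crosses $\nu$ transversely, and therefore crosses $g$ transversely. For large $n$, an $\al_n$-line then separates two distant terms of the itinerary. This is a contradiction.
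\end{proof}

\subsection{The flaring inequality}

Put $D_1=D_0+2\de$, and fix an integer $h\ge2D_1+2\de+4$. We need a version of Theorem \ref{thm:C} that allows the sequence to turn a corner far from $\si_0$.

\begin{defn}\label{def:straight}
A finite sequence of multicurves $(\si_i)$, with chosen components $c_i\subset\si_i$, is \emph{straight at $0$} if
\begin{enumerate}
\item[(i)] the terms with $|i|\le4h$ form part of a tight geodesic;
\item[(ii)] $d(c_0,c_i)\ge4h$ whenever $|i|\ge4h$;
\item[(iii)] $(c_i|c_l)_{c_j}\le\de$ whenever $i<j<l$ and $|j|\le h$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:flare}
There is an integer $B=B(S)$ such that, if $(\si_i)$ is straight at $0$ and $i,j\ge1$, then every segment $\ga$ satisfies
\[|\ga|_{\si_0}\le B\left(\frac{|\ga|_{\si_{-i}}}{d(c_0,c_{-i})}+\frac{|\ga|_{\si_j}}{d(c_0,c_j)}+1\right).\]
\end{prop}

Tight geodesics are straight, so Theorem \ref{thm:C} is a special case.

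\begin{proof}
Write $d_-=d(c_0,c_{-i})$ and $d_+=d(c_0,c_j)$, and let $W$ be the expression in parentheses.

\paragraph{Step 1: moving the ends closer.}
If $j\le4h$, put $\be=\si_j$. Then $|\ga|_\be\le4hW$.

Suppose that $j>4h$. By (ii) and (iii), $c_{-i}$ and $c_j$ fill, and $c_h$ is within $2\de$ of a geodesic between them. By (C4) there is a curve $\be$, minimal for $(c_{-i},c_j)$, with $d(\be,c_h)\le D_1$. We have
\[d(\be,c_{-i})\ge d_-+h-2\de-D_1\ge d_-+1,\qquad d(\be,c_j)\ge d_+-h-D_1\ge d_+/2+1.\]
Thus $i(\be,c_{-i})\ge d_-$ and $i(\be,c_j)\ge d_+/2$. Lemma \ref{lem:minimal} again gives $|\ga|_\be\le4hW$.

Define $\al$ in the same way on the negative side. The $\al$-lines and $\be$-lines cut $\ga$ into at most $8hW+1$ pieces. So it suffices to bound $|\ga|_{\si_0}$, in terms of $S$ alone, when $|\ga|_\al=|\ga|_\be=0$.

\paragraph{Step 2: the case $i=j=1$.}
Here $\si_0$ is the boundary of the subsurface $F$ filled by $\al\cup\be$. A segment that crosses three $\si_0$-lines contains a lift of an essential arc of $F$, and so meets $\al\cup\be$.

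\paragraph{Step 3: the other cases.}
Now $\al\cup\be$ fills $S$. We check the hypothesis of Lemma \ref{lem:polygon} for each component $\si$ of $\si_0$. It holds for $Z=S$, since $d(\si,\be)\le4h+1$. Let $Z$ be a proper subsurface cut by $\si$.

Define the \emph{positive chain} to be $\si_0,\dots,\si_j$ if $j\le4h$. Otherwise let it be $\si_0,\dots,\si_h$ followed by a geodesic from $c_h$ to $\be$, which we call its \emph{tail}. Define the negative chain likewise.

Suppose that each chain has a term that does not cut $Z$. These two terms are at distance at most $2$. Each tail is at distance at least $h-2D_1-1>2$ from the other chain, so neither term is in a tail. They must therefore be $\si_{-1}$ and $\si_1$. Then $Z$ can be isotoped off the subsurface that they fill, and so is not cut by $\si_0$. This is a contradiction.

Hence every term of one chain cuts $Z$. Choose in each $\si_l$ of that chain a component cutting $Z$. By (C3) these components form a geodesic. Applying (C2) to this geodesic and to the tail bounds $d_Z(\si,\al)$ or $d_Z(\si,\be)$.
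\end{proof}

\section{A linear bound for immersed complexes}\label{sec:bands}

This section proves Theorem \ref{thm:D}. We first fix the constants. Set $\la=\max\{4kB,4h\}$. For an integer $E\ge0$, define
\begin{equation}\label{eq:constants}
\begin{aligned}
q&=2E+2\la, & A&=(4q+1)(B+1),\\
N&=16k(2k+1)(A+1),\qquad & \psi(E)&=q+2\la N.
\end{aligned}
\end{equation}
The constant $L(S,k)$ of Theorem \ref{thm:A} is the one that Lemma \ref{lem:tree} provides for this $\psi$. For the rest of the paper, $Q\ne1$ is $k$-generated with $\disp(Q)\ge L$, and $E$ is given by that lemma.

\subsection{The tree $T$ and the complex $\ca X$}

Call the vertices of the tree in Lemma \ref{lem:tree} \emph{corners}, and call its edges \emph{long edges}. Subdivide each long edge, equivariantly, along a tight geodesic between the curves at its ends. This gives a tree $T$ with a multicurve $\si_v$ at each vertex $v$. Adjacent vertices carry disjoint multicurves. Choose components $c_v\subset\si_v$, and put $\De=T/Q$.

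On each long edge we equivariantly \emph{mark} at least $N$ vertices. The two outermost marks are at distance $E+\la$ from the corners, and consecutive marks are between $\la$ and $2\la$ apart. A \emph{span} at a vertex $v$ is a reduced path in $T$ that starts at $v$ and stops at the first marked vertex other than $v$. A span has at most $q$ edges, and there are at most $2k$ spans at each vertex.

Write $\ca T_v=\ca T_{\si_v}$. For an edge $e=vw$, write $\ca T_e=\ca T_{\si_v\cup\si_w}$. There are collapse maps $\ca T_v\leftarrow\ca T_e\to\ca T_w$. Let $\ca X\to T$ be the union of their mapping cylinders. This is a contractible simplicial $2$-complex on which $\Ga_Q$ acts. Its cells are as follows.
\begin{itemize}
\item The vertices over $v$ are the $\si_v$-regions.
\item The \emph{fiber edges} over $v$ are the $\si_v$-lines.
\item A \emph{cross edge} over $e=vw$ joins a $\si_v$-region to a $\si_w$-region that meets it.
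\item For each fiber edge over $v$ and each edge $e=vw$, there is one triangle over $e$ with that edge as its \emph{base}. Its \emph{apex} is the $\si_w$-region containing the line.
\end{itemize}
Distances in $\ca X$ are measured in the $1$-skeleton. A \emph{section} over a path in $T$ is a lift of that path made of cross edges. A section can always be extended over a longer path.

\begin{lem}[Sections flare]\label{lem:sections}
Let $t$ be a marked vertex. Take two spans at $t$ with different first edges, ending at $t_-$ and $t_+$, and two sections over their union. Let $\rho,\rho_-,\rho_+$ be the distances between the sections in $\ca T_t,\ca T_{t_-},\ca T_{t_+}$. Then
\[\rho\le\frac{\rho_-+\rho_+}{4k}+A.\]
\end{lem}

\begin{proof}
Index the vertices of the union by integers, with $t$ at $0$ and $t_+$ at $n$. We first check that the sequence $(\si_i)$ is straight at $0$, and that its ends are at distance at least $\la$ from $c_0$. This is clear if the path contains no corner.

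Otherwise it contains exactly one corner, say at index $p=E+\la$. For $j<p<l$ we have $(c_j|c_l)_{c_p}\le E$, so $(c_p|c_l)_{c_j}\ge p-j-E$. In particular $d(c_0,c_l)\ge\la$. If also $i<j\le h$, then $(c_i|c_p)_{c_j}=0$ and $(c_p|c_l)_{c_j}>\de$. By (C1), $(c_i|c_l)_{c_j}\le\de$, as required.

Let $(R_i)$ and $(R_i')$ be the regions forming the two sections, and let $\ga=\ga_0$ be a segment from $R_0$ to $R_0'$. Thus $\rho=|\ga|_{\si_0}$. For $0\le i<n$, let $\ga_{i+1}$ be the part of $\ga_i$ strictly between its first and last $\si_i$-lines. It may be empty.

\emph{Claim.} Every $\si_i$-line that meets $\ga_i$ separates $R_i$ from $R_i'$.

This holds for $i=0$. A $\si_{i+1}$-line meeting $\ga_{i+1}$ is disjoint from the first and last $\si_i$-lines of $\ga_i$, and separates them. By induction it separates $R_i$ from $R'_i$. Since $R_{i+1}$ meets $R_i$ and $R'_{i+1}$ meets $R'_i$, it also separates $R_{i+1}$ from $R'_{i+1}$. This proves the claim.

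So at most $2q$ points divide $\ga$ into $\ga_n$, which meets at most $\rho_+$ of the $\si_n$-lines, and other pieces, each of which misses $\si_i$ for some $0\le i<n$. Do the same on the negative side, and take the common refinement. It has at most $4q+1$ pieces.

Pieces that miss $\si_0$ contribute nothing to $\rho$. To each other piece apply Proposition \ref{prop:flare}. On each side, use a multicurve that the piece misses if it was discarded on that side, and the end multicurve otherwise. Summing, and counting the division points, gives $\rho\le(B/\la)(\rho_-+\rho_+)+(4q+1)B+4q$.
\end{proof}

\subsection{Immersed complexes, cost and bands}

From now on, $G<\Ga_Q$ is as in Theorem \ref{thm:B}. Since $Q$ acts freely on $T$, an element of $\Ga_Q$ that preserves a cell of $\ca X$ is a non-filling element of $\pi_1(S)$. Thus $G$ acts freely on $\ca X$. Put $X=\ca X/G$.

Let $Y\to X$ be an \emph{immersion}, that is, a locally injective combinatorial map, with $Y$ finite. An edge of $Y$ is \emph{free} if it lies in exactly one triangle. For the rest of this section we replace $Y$ by the union of its triangles. This does not increase $b_1$, and all the definitions below refer to this union.

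For a vertex $v$ of $\De$, let $Y_v$ be the graph formed by the vertices and fiber edges of $Y$ over $v$. For an edge $e$ of $\De$, let $Y_e$ be the fiber over its midpoint. The vertices of $Y_e$ are cross edges and its edges are triangles. These finite graphs may be disconnected. Their paths lift to the trees $\ca T_v$ and $\ca T_e$, and they inherit cyclic orders at their vertices. If $e=vw$, there is a map $Y_e\to Y_v$. It collapses the triangles with apex over $v$, and sends the others injectively to their bases.

\begin{defn}\label{def:short}
A reduced path in $\ca T_v$ is \emph{short} if there are two spans at $v$, with different first edges, such that the following holds for each span: any two vertices of the path are the starting points of sections over the span that have a common endpoint.

A \emph{short arc} in $Y_v$ is a path with no repeated edge, whose interior vertices are bivalent in $Y_v$ and whose lifts are short.

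A \emph{band} is a path in some $Y_e$ with no repeated edge, whose interior vertices are bivalent, and whose images at the two ends of $e$ are short arcs or points. These images are its \emph{sides}.

Finally, $\cost(Y)$ is the number of free cross edges plus the least number of short arcs needed to cover the free fiber edges.
\end{defn}

A single fiber edge is short, and so is any subpath of a short path. A lift of a band to $\ca X$ has diameter at most $2q+1$.

\begin{rmk}
Near a corner, the multicurves along a line of $T$ need not be tight. There a path with many edges can be short. This is why we count bands and not triangles.
\end{rmk}

\subsection{Counting surgeries}

Write $r_v=-\chi(Y_v)$ and $r_e=-\chi(Y_e)$, so that $-\chi(Y)=\sum r_v-\sum r_e$. Let $m_v$ be the number of edges of $Y_v$, and put
\[M=\sum_{t\in\De\text{ marked}}m_t.\]
Let $\phi$ be the number of free cross edges, and let $\phi_v$ be the number that have an endpoint over $v$. Thus $\sum\phi_v=2\phi$.

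Let $y$ be a vertex of $Y_v$, and let $e$ be an edge at $v$. The preimage $F(y,e)$ of $y$ in $Y_e$ lies in the link of $y$, and this link embeds in a link of $\ca X$. So $F(y,e)$ is a forest, embedded in the planar tree $\ca T_e$. \emph{This is where the filling hypothesis is used.}

If $y$ has valence at most $1$ in $Y_v$, then its whole link is a forest with at least two leaves. One of these leaves is a free cross edge. Hence
\begin{equation}\label{eq:leaves}
Y_v\text{ has at most $\phi_v$ vertices of valence at most }1.
\end{equation}

A \emph{dart} is an oriented edge. Its \emph{successor} is the dart that leaves its head next after its reverse, in the cyclic order. The orbits of the successor map are the \emph{boundary cycles}, and their subpaths are \emph{boundary paths}. The boundary cycles of $Y_v$ have total length $2m_v$.

Say that a dart of $Y_v$ \emph{extends over $e$} if its edge is the base of a triangle of $Y$ over $e$. We then regard it as a dart of $Y_e$ as well. Such a dart is \emph{$e$-broken} if the next dart of $Y_v$ along its boundary cycle in $Y_e$ is not its successor in $Y_v$. Fix a family of short arcs realizing $\cost(Y)$. A dart of $Y_v$ is \emph{bad} if
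\begin{itemize}
\item it is $e$-broken for some $e$, or
\item its head has valence $1$, or
\item it is the last dart of one of the chosen short arcs, in either orientation.
\end{itemize}
Let $b$ be the total number of bad darts. Define
\[\loss(v,e)=r_v-r_e+\phi_v,\qquad\Lambda=\sum_{v\in e}\loss(v,e),\]
where the sum is over all incident pairs in $\De$.

\begin{lem}\label{lem:bad}
Each $\loss(v,e)$ is nonnegative, and $b\le4\Lambda+2\cost(Y)$.
\end{lem}

\begin{proof}
For a vertex $y$ of $Y_v$, let $n_y$ be the number of components of $F(y,e)$. Let $u_y$ be the number of half-edges at $y$ that do not extend over $e$. Collapsing the forests shows that
\[r_v-r_e=\sum_y\left(n_y-1+u_y/2\right).\]
Each term is at least $-1$, and is negative only if $y$ has valence at most $1$. By \eqref{eq:leaves}, $\loss(v,e)$ is at least the sum of the positive terms.

Suppose that $n_y\ge1$. Partition the half-edges at $y$ that extend over $e$ according to the component of $F(y,e)$ to which they attach, and make the others singletons. The components are disjoint subtrees of a planar tree, so this partition is noncrossing. A dart with head $y$ that extends over $e$ is $e$-broken only if its reverse and its successor lie in different blocks.

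A noncrossing partition into $n$ blocks has at most $2(n-1)$ cyclically adjacent pairs in different blocks. (Remove a block that is an interval, and use induction.) So at most $2(n_y+u_y-1)\le4(n_y-1+u_y/2)$ darts with head $y$ are $e$-broken. This gives at most $4\Lambda$ broken darts in all. The other bad darts number at most $2\phi$ plus twice the number of chosen arcs.
\end{proof}

The next estimate is the reason for requiring long edges.

\begin{lem}\label{lem:euler}
$\Lambda\le2k\big(b_1(Y)+4\phi+M/N\big)$.
\end{lem}

\begin{proof}
On each long edge of $\De$, choose a marked vertex $t$ with $m_t$ least, and call it the \emph{cut}. The sum of $r_t$ over the cuts is at most $M/N$, since $r_t\le m_t$. Orient each edge $e$ toward the cut on its long edge, and let $e^+$ be its head. A corner is the head of no edge, a cut is the head of two, and every other vertex is the head of one. Therefore
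\[-\chi(Y)=\sum_{\text{corners}}r_v+\sum_e(r_{e^+}-r_e)-\sum_{\text{cuts}}r_t.\]
By Lemma \ref{lem:bad}, $r_{e^+}-r_e\ge-\phi_{e^+}$. Since $-\chi(Y)\le b_1(Y)$, we get
\[\sum_{\text{corners}}(r_v+\phi_v)\le b_1(Y)+4\phi+M/N.\]
Each term on the left is nonnegative by \eqref{eq:leaves}. The lemma now follows from the identity
\[\Lambda=-2\chi(Y)+4\phi+\sum_{\text{corners}}(\deg v-2)(r_v+\phi_v)\]
and the bound $\deg v\le2k$.
\end{proof}

\subsection{Pushing boundary paths}

For a vertex $w$ of $T$, we write $Y_w$ for the graph over its image in $\De$. The length of a path $P$ is $|P|$.

\begin{lem}\label{lem:push}
Let $\ca B$ be a set of darts of the graphs $Y_w$ that contains all bad darts. Fix a vertex $v$ of $T$. Let $n$ be the sum, over the vertices $w$ on the spans at $v$, of the number of darts of $\ca B$ in $Y_w$.

By at most $n$ operations, each deleting a dart or cutting between two darts, the boundary cycles of $Y_v$ can be divided into \emph{pieces} that contain no dart of $\ca B$. The pieces are untouched cycles and at most $n$ paths. Each piece $P$ can be assigned two spans at $v$ with different first edges. For each of these spans, with endpoint $w$, there is a possibly empty boundary path or cycle $P^w$ in $Y_w$ such that:
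\begin{enumerate}
\item[(a)] For a fixed span, the $P^w$ contain no dart of $\ca B$, and no dart occurs in them twice.
\item[(b)] If $P$ is a path, then any two vertices of a lift of $P$ start sections over the span whose ends are at distance at most $|P^w|$ in $\ca T_w$.
\item[(c)] If $P$ is a cycle, then $P^w$ is nonempty. The ends of a lift of the $j$-fold iterate of $P$ start sections whose ends are at distance at most $j|P^w|$.
\end{enumerate}
\end{lem}

\begin{proof}
We first describe one step. Let $e=uw$, and let $P$ be a boundary path in $Y_u$ with no bad dart, whose first dart extends over $e$. Since no dart is $e$-broken, all darts of $P$ extend over $e$. They are the consecutive darts of $Y_u$ along a boundary path $P'$ in $Y_e$, which runs from the first dart of $P$ to the last. The \emph{push} of $P$ is the sequence of darts of $Y_w$ in $P'$. It has the following properties.
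\begin{itemize}
\item It is a path in $Y_w$, and each subpath with no bad dart is a boundary path.
\item The ends of $P'$ are cross edges joining the ends of $P$ to the ends of the push. The same holds for lifts to $\ca X$.
\item Subpaths push to subpaths, and paths with no common dart have pushes with no common dart.
\item Each dart $a$ of the push lies between two consecutive darts of $P$. If we cut $P$ there, or delete one of these two darts, then $a$ lies in the push of neither part.
\end{itemize}
By the last property and induction, any given dart of an iterated push can be eliminated by a single cut of the original path.

Cycles are pushed in the same way. A boundary cycle with no bad dart is reduced, so it lifts to a line in a tree and represents a nontrivial conjugacy class in $G$. Its push represents the same class, and so is nonempty.

Now delete the darts of $\ca B$ from the boundary cycles of $Y_v$. We push each piece away from $v$ in two directions, one edge at a time. Whenever a dart of $\ca B$ appears in a push, we eliminate it by cutting the original piece. The new pieces inherit the directions already chosen. Suppose that a piece or its push has reached the vertex $u$, not the end of a span. There are three cases.

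\emph{Case 1: its first dart is not on a free edge.} Then it extends over two edges at $u$. If $u=v$, push over both. Otherwise push over one that does not lead back toward $v$.

\emph{Case 2: its first dart is on a free edge.} This edge lies in one of the chosen short arcs. The interior of the arc is bivalent and its last dart is bad, so the whole path lies in the arc. In particular it is not a cycle. Definition \ref{def:short} gives two spans at $u$ over which sections can be made to meet. If $u=v$, assign both. Otherwise complete the span with one that does not lead back toward $v$. Take $P^w$ to be empty.

\emph{Case 3: it is empty.} Then the sections have met. Continue them together to the end of any span, and take $P^w$ to be empty.

At a given vertex of $T$, each dart appears in at most one push. So at most $n$ operations are used, and (a)--(c) follow from the properties above.
\end{proof}

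\subsection{Proof of Theorem \ref{thm:D}}

Put $\kappa=b_1(Y)+\cost(Y)$. Implied constants may depend on $S$, $k$ and $T$, but not on $Y$.

\paragraph{Step 1: the marked fibers.}
Apply Lemma \ref{lem:push} at a marked vertex $t$, with $\ca B$ the set of bad darts. Let $n_t$ be the number $n$ in that lemma. The pieces are reduced, since they do not turn at a vertex of valence $1$. If the spans assigned to $P$ end at $w$ and $w'$, then Lemma \ref{lem:sections} gives
\[|P|\le\frac{|P^w|+|P^{w'}|}{4k}+A.\]
For a cycle the term $A$ can be dropped, by letting $j\to\infty$ in (c). Sum over the pieces, add the deleted darts, and use (a):
\[2m_t\le\frac1{4k}\sum_w2m_w+(A+1)n_t,\]
where $w$ runs over the ends of the spans at $t$.

Now sum over the marked vertices of $\De$. A marked vertex of $T$ is the end of at most $2k$ spans that start at marked vertices. Any vertex of $T$ lies on the spans of at most $2k+1$ marked vertices. Hence $2M\le M+(A+1)(2k+1)b$. By Lemmas \ref{lem:bad} and \ref{lem:euler} and the choice of $N$ in \eqref{eq:constants},
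\[M\le(A+1)(2k+1)\,b\le\frac{8k(2k+1)(A+1)}{N}M+O(\kappa)=\frac M2+O(\kappa).\]
So $M$, $\Lambda$ and $b$ are all $O(\kappa)$.

\paragraph{Step 2: branching in the other fibers.}
We have $r_t\le m_t$ at marked vertices, and $|r_v-r_e|\le\loss(v,e)+\phi_v$ for all incident pairs. So every $r_v$ and $r_e$ is bounded above by $O(\kappa)$. Each $Y_v$ and $Y_e$ has at most $\phi$ vertices of valence at most $1$. It follows that in each of these graphs only $O(\kappa)$ half-edges are attached to vertices that are not bivalent.

\paragraph{Step 3: the bands.}
Apply Lemma \ref{lem:push} at each unmarked vertex $v$. This time let $\ca B$ consist of the bad darts and all darts over marked vertices. Its size is $O(\kappa)$ by Step 1. By (a), every $P^w$ is empty. By (c) no piece is a cycle, and by (b) every piece lifts to a short path.

Call an edge of $Y_v$ \emph{special} if $v$ is marked, or if the edge meets a vertex that is not bivalent, or if one of its darts is deleted or is the first or last dart of a piece. There are $O(\kappa)$ special edges. A reduced path with no special edge is a boundary path inside a single piece, and so is a short arc.

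Cut each $Y_e$ at its non-bivalent vertices, and at both ends of each triangle whose base is special. No circle survives uncut, because it would map to a closed reduced path with no special edge. So $Y_e$ falls into $O(\kappa)$ paths. Each of them either is a single triangle or has sides that are reduced and contain no special edge. In both cases it is a band. \qed

\section{From the linear bound to convex cocompactness}\label{sec:cc}

The goal of this section is the following proposition, from which Theorems \ref{thm:A} and \ref{thm:B} follow quickly.

\begin{prop}\label{prop:qi}
The orbit map $G\to\ca X$ is a quasi-isometric embedding.
\end{prop}

Fix a vertex $o\in\ca X$. Choose a finite connected graph $Y_0\subset X$ that contains the image of $o$ and whose fundamental group maps onto $G$. Its preimage $\wt Y_0\subset\ca X$ is connected. Let $n_0$ be the number of edges of $Y_0$. Put $c=2q+1$, and let $C$ be an integer for which Theorem \ref{thm:D} holds.

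Call an immersion $Y\to X$ of a finite connected complex \emph{anchored} if it extends the inclusion of $Y_0$ and $\pi_1(Y_0)\to\pi_1(Y)$ is onto. Then $b_1(Y)\le n_0$. Call it \emph{closed} if, in addition, all of its free edges lie in $Y_0$.

Recall that a combinatorial map from a finite connected complex can be \emph{folded}: it factors as a surjective, $\pi_1$-surjective map followed by an immersion. To see this, perform Stallings folds on the $1$-skeleton and then identify duplicate triangles.

Let $\omega$ be an edge path in $\ca X$ with ends in $\wt Y_0$. Close it up with a path $\omega_0$ in $\wt Y_0$, and choose a reduced van Kampen diagram $D\to\ca X$ for the resulting loop. We call $D$ a \emph{diagram for $\omega$}. Distances between parts of $D$ always mean distances between their images in $\ca X$.

Wedge $D$ to $Y_0$ at an end of $\omega$, and fold the resulting map to $X$. This gives an anchored immersion $Y(D)\to X$. By uniqueness of path lifting, $\omega_0$ maps into $Y_0\subset Y(D)$. Since $D$ is reduced, the two triangles at an interior edge of $D$ have distinct images. So every free edge of $Y(D)$ lies in $Y_0$ or in the image of $\omega$. By Theorem \ref{thm:D},
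\begin{equation}\label{eq:start}
Y(D)\text{ has a partition into at most }C(2n_0+|\omega|)\text{ bands.}
\end{equation}

\subsection{Step 1: diagrams have logarithmic depth}

\begin{lem}\label{lem:closed}
The triangles of all closed anchored complexes map into a single bounded subset of $X$.
\end{lem}

\begin{proof}
Given finitely many closed anchored complexes, wedge them at a vertex of $Y_0$ and fold. The result is again anchored and closed, so it has at most $2Cn_0$ bands. Each band has diameter at most $c$. So among all vertices of the triangles in question, at most $2Cn_0$ can have images pairwise more than $c$ apart.
\end{proof}

Fix a diagram $D$ for $\omega$. Say that an anchored subcomplex $Y\subset Y(D)$ has \emph{level $j$} if it contains the image of every triangle of $D$ at distance at least $j$ from $\omega$.

\begin{lem}\label{lem:trim}
Suppose that $Y$ has level $j$ and has a partition into $n$ bands. For each integer $J\ge1$ there is an anchored subcomplex $Y'\subset Y$ of level $j+1+Jc$ with
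\[\cost(Y')\le n_0+4\left\lfloor\frac{n+n_0}J\right\rfloor.\]
If $J>n+n_0$, then $Y'$ can be taken to be closed.
\end{lem}

\begin{proof}
Subdivide the bands so that no interior cross edge of a band lies in $Y_0$. This leaves at most $n+n_0$ bands.

Let $\tau$ be a triangle of $D$ whose image lies in $Y$. Lift the band containing this image to $\ca X$, compatibly with the map $\tau\to\ca X$. The \emph{depth} of $\tau$ is the distance from $\omega$ to the lifted band. For $i>j$, let $Z_i\subset Y$ be the union of the images of the triangles of depth at least $i$.

Let $\tau$ have depth at least $i>j$, and consider an edge of $\tau$ that does not map into $Y_0$. This edge is on neither $\omega_0$ nor $\omega$, so it lies in a second triangle $\tau'$ of $D$. The distance from $\tau'$ to $\omega$ is at least $j$, so $\tau'$ maps into $Y$. Its image differs from that of $\tau$, and its depth is at least $i-c$. If the edge is an interior cross edge of a band, then it lies in only two triangles of $Y$, so $\tau$ and $\tau'$ have the same lifted band and the same depth. We conclude that, for $i>j$,
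\begin{itemize}
\item $Z_i$ is a union of bands;
\item no edge of $Z_{i+c}$ outside $Y_0$ is free in $Z_i$.
\end{itemize}

Choose $i=j+1+lc$, with $0\le l<J$, so that at most $\lfloor(n+n_0)/J\rfloor$ bands lie in $Z_i$ but not in $Z_{i+c}$. Starting from $Y$, repeatedly collapse a triangle not in $Z_i$ through a free edge not in $Y_0$. When no more collapses are possible, call the result $Y'$. It is anchored. It contains $Z_i$, and so has level $i+c$.

A free edge of $Y'$ outside $Y_0$ is a free edge of $Z_i$. So it belongs to one of the bands just counted. Each such band accounts for at most two free cross edges. Its free fiber edges are covered by its two sides, which are still short arcs in $Y'$.
\end{proof}

\begin{lem}\label{lem:log}
There is a constant $K$ such that every vertex of every diagram for $\omega$ lies within $K\log(|\omega|+2)$ of $\omega\cup\wt Y_0$.
\end{lem}

\begin{proof}
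Start with $Y(D)$, which has level $0$. Apply Lemma \ref{lem:trim} with $J=8C$, and then Theorem \ref{thm:D}. This raises the level by a constant, and replaces the number $n$ of bands by at most $(n+n_0)/2+2Cn_0$. By \eqref{eq:start}, after $O(\log(|\omega|+2))$ rounds the number of bands is at most a constant that does not depend on $\omega$.

One more application of Lemma \ref{lem:trim}, with a larger constant $J$, gives a closed anchored complex of level $O(\log(|\omega|+2))$. By Lemma \ref{lem:closed}, all triangles of $D$ farther than this from $\omega$ lie uniformly close to $\wt Y_0$. A vertex of $D$ that is in no triangle lies on $\omega\cup\omega_0$.
\end{proof}

\subsection{Step 2: the orbit is quasiconvex}

\begin{lem}\label{lem:qc}
Geodesics of $\ca X$ with ends in $\wt Y_0$ stay within a bounded distance of $\wt Y_0$.
\end{lem}

\begin{proof}
Let $p$ be a vertex of such a geodesic at the maximal distance $R$ from $\wt Y_0$. Follow the geodesic from $p$ in both directions for distance $2R$, stopping early if it ends. Join the two points reached to $\wt Y_0$ by shortest paths. This gives a path $\omega$ of length at most $6R$. Let $D$ be a diagram for it.

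Write $\omega=\omega_1\omega_2\omega_3$, where $\omega_2$ is the part of the geodesic within $\lfloor R/2\rfloor$ of $p$. Put $U_0=\wt Y_0$, and $U_i=\omega_i$ for $i=1,2,3$. The sets $U_0$ and $U_2$ are at distance at least $R/2$. The sets $U_1$ and $U_3$ are at distance at least $R-1$.

Let $\rho=K\log(6R+2)$, and suppose that $2\rho+1<R/2$. By Lemma \ref{lem:log}, we can give each vertex of $D$ a color $i\in\mathbb Z/4$ so that it lies within $\rho$ of $U_i$. Adjacent vertices never have opposite colors. So the coloring defines a simplicial map from $D$ to a $4$-cycle.

The boundary arc $\omega_i$ avoids the color $i+2$, for each $i$. Therefore $\partial D$ maps to the $4$-cycle with degree $\pm1$. This is impossible, since $D$ is contractible. Hence $R/2\le2\rho+1$, which bounds $R$.
\end{proof}

\subsection{Step 3: the action is proper}

The complex $\ca X$ is not locally finite, so one more argument is needed.

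\begin{lem}\label{lem:proper}
For each $R$, only finitely many $g\in G$ move $o$ a distance at most $R$.
\end{lem}

\begin{proof}
Let $\omega$ be a path from $o$ to $go$ of length at most $R$, and let $D$ be a diagram for it. The image of $\omega$ in $Y(D)$ is a loop $\bar\omega$. By \eqref{eq:start}, the number of bands of $Y(D)$ is bounded in terms of $R$. This remains true after we subdivide the bands along the cross edges of $Y_0\cup\bar\omega$.

Give $Y(D)$ a coarser cell structure. The vertices are those of $Y_0\cup\bar\omega$ and the endpoints of the sides of the bands. The edges are those of $Y_0\cup\bar\omega$, the cross edges at the ends of the bands, and the subarcs into which the vertices divide the sides. The $2$-cells are the bands. Sides have bivalent interior, so two of these subarcs either coincide or have disjoint interiors. Thus both the number of cells and the lengths of the attaching maps are bounded.

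So there are only finitely many triples $(Y(D),Y_0,\bar\omega)$, up to homeomorphisms that are the identity on $Y_0$. In each triple, $\bar\omega$ is homotopic to some based loop in $Y_0$, because $Y(D)$ is anchored. That loop determines $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:qi}]
By Lemma \ref{lem:qc}, each vertex of a geodesic from $o$ to $go$ is uniformly close to a point of the orbit $Go$. By Lemma \ref{lem:proper}, consecutive such points differ by elements of a fixed finite subset of $G$. So the word length of $g$ is bounded linearly by the distance from $o$ to $go$. The reverse bound holds for every orbit map.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

If $Q=1$, then Theorem \ref{thm:B} holds because surface groups are locally quasiconvex, and Theorem \ref{thm:A} is \cite[Thm.\ 6.1]{KLS}. Suppose that $Q\ne1$. By Lemma \ref{lem:tree}, $Q$ is free and convex cocompact, so $\Ga_Q$ is hyperbolic \cite{FM}.

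Let $G$ be as in Theorem \ref{thm:B}. The orbit map $\Ga_Q\to\ca X$ is Lipschitz, and its restriction to $G$ is a quasi-isometric embedding by Proposition \ref{prop:qi}. So $G$ is undistorted in $\Ga_Q$, and hence quasiconvex. This proves Theorem \ref{thm:B}.

Now let $G<\Ga_Q$ be finitely generated and purely pseudo-Anosov. The nontrivial elements of $G\cap\pi_1(S)$ fill, so $G$ is quasi-isometrically embedded in $\Ga_Q$ by Theorem \ref{thm:B}. According to \cite[Thm.\ 1.2]{DKL}, if $S$ is closed and $Q$ is convex cocompact, then every finitely generated, quasi-isometrically embedded, purely pseudo-Anosov subgroup of $\Ga_Q$ is convex cocompact in $\Mod(S,x)$. This proves Theorem \ref{thm:A}. \qed

\section*{Notation guide}

\begin{tabular}{ll}
$\Ga_Q$ & preimage of $Q<\Mod(S)$ in $\Mod(S,x)$\\
$|\ga|_\mu$ & number of $\mu$-lines that meet the segment $\ga$\\
$T$, $\De$ & subdivided $Q$-tree and its quotient graph\\
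$\si_v$, $\ca T_v$ & multicurve at a vertex of $T$ and its dual tree\\
$\ca X$, $X$ & tree of trees over $T$ and its quotient by $G$\\
$Y_v$, $Y_e$ & fibers of an immersed complex $Y$\\
$r_v$, $m_v$ & $-\chi(Y_v)$ and the number of edges of $Y_v$\\
$M$ & number of fiber edges over marked vertices\\
$\phi$, $b$, $\Lambda$ & numbers of free cross edges and bad darts, and total loss\\
$Y_0$ & finite graph in $X$ that carries $G$\\
$Y(D)$ & folded union of $Y_0$ and a diagram $D$
\end{tabular}

\end{document}
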